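\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Moduli of curves in positive characteristic]{On the \'etale homotopy type of\\ the moduli stack of curves\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\begin{abstract}
In characteristic zero the \'etale homotopy type of the moduli stack
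$\M_g$ of smooth curves is determined by the mapping class group, and
it is an old question whether it is a $K(\pi,1)$. We consider
characteristic $p$. For $g\geq 3$ we prove that every finite \'etale
cover of $\M_g$ is tame along the Deligne--Mumford boundary, so the
fundamental group is a finitely presented quotient of the profinite
mapping class group. We then show that $\M_g$ is not an \'etale
$K(\pi,1)$ when $g=3$ or $g>p^2/2$.
\end{abstract}
\maketitle

\section{Introduction}

This note is about the effect of wild ramification on the \'etale
homotopy type of the moduli stack of curves. We find that it
contributes nothing to the fundamental group, and that it produces
infinite higher homotopy groups.

Write $\M_g$ for the stack of smooth proper curves of genus $g$, write
$\bM_g$ for its Deligne--Mumford compactification, and let $\Gamma_g$
be the mapping class group. Over $\overline{\Q}$ the \'etale homotopy
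types of both stacks have topological models. Oda \cite{Oda} identified
the first with the Artin--Mazur completion of $B\Gamma_g$, and Ebert
and Giansiracusa \cite{EG} identified the second with the completion of
the classifying space of the Charney--Lee category. It is not known
whether $\M_g\otimes\overline{\Q}$ is an \emph{\'etale $K(\pi,1)$},
meaning that its higher \'etale homotopy groups vanish. The question is
discussed in \cite{Oda}; it asks whether $\Gamma_g$ is good in the
sense of Serre, and the answer is yes for $g\leq 2$.

From now on we work over an algebraically closed field $k$ of
characteristic $p>0$. Since $\M_g$ is not proper, the specialization
theorems only describe those covers that are tamely ramified along the
boundary. For a general open variety these are a small part of all
covers. An affine variety of positive dimension has infinitely many
covers of degree $p$, and Achinger \cite{Achinger} proved that it has
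enough wild covers to make it an \'etale $K(\pi,1)$. This applies to
$\M_2$, which has an affine finite \'etale cover. In higher genus the
situation is the opposite one.

\begin{theorem}\label{tame-theorem}
If $g\geq 3$, then every finite \'etale cover of $\M_g$ is tamely
ramified along the boundary of $\bM_g$.
\end{theorem}

There is no restriction on $p$ or on the degree of the cover.
Grothendieck's specialization theorem therefore applies to the whole
fundamental group.

\begin{corollary}\label{pi1-corollary}
If $g\geq 3$, then $\pi_1(\M_g)$ is a quotient of the profinite
completion $\widehat{\Gamma}_g$, and it is finitely presented as a
profinite group. The coarse moduli space of $\M_g$ is simply connected.
\end{corollary}

Thus every $\ell$-adic local system on $\M_g$ in characteristic $p$
arises from a representation of the mapping class group. The last
assertion extends a theorem of Maclachlan \cite{Maclachlan} over
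$\mathbb{C}$.

Our second theorem answers the $K(\pi,1)$ question in each positive
characteristic, with finitely many genera left over.

\begin{theorem}\label{main-theorem}
Suppose that $g=3$ or $g>p^2/2$. Then $\M_g$ is not an \'etale
$K(\pi,1)$. More precisely, its universal pro-\'etale cover has
infinite-dimensional cohomology with coefficients in $\Fp$, so one of
its higher \'etale homotopy groups is infinite.
\end{theorem}

For $p=2$ and $p=3$ the proof covers every $g\geq 3$ (Remark
\ref{range-remark}). We do not settle the remaining genera for larger
$p$, we do not treat marked points, and the theorem does not decide the
question in characteristic zero.

The proof of Theorem \ref{tame-theorem} rests on the fact that each
boundary divisor is swept out by complete curves on which its conormal
bundle is at least as positive as the rest of the cotangent bundle.
This limits how fast poles can grow when functions on a cover are
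differentiated, and the limit is exactly the one that excludes wild
ramification. The use of differential operators to detect tameness
comes from Gieseker \cite{Gieseker} and Kindler \cite{Kindler}. The
leading terms that we study play the role of the characteristic form in
the ramification theory of Abbes and Saito \cite{AS,Saito}, although we
need no results of that theory. Theorem \ref{main-theorem} then follows
by exhibiting infinitely many mod $p$ classes, of which tame covers can
account for only finitely many. For large $g$ we find them by applying
Smith theory to automorphisms of order $p$.

\section{Level structures and tame covers}\label{level-section}

We first fix a finite cover that lets us replace the stack by a
variety. Pikaart and de Jong \cite{PdJ} constructed, for each
$N\geq 3$, non-abelian level structures whose compactified moduli
spaces are smooth and projective over $\Z[1/N]$. Take $N$ prime to $p$
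and choose a connected component over the Witt vectors $W(k)$. Its
special fiber gives a smooth connected projective variety
$\overline{U}$, an open subvariety $U$ whose complement is a divisor
with normal crossings, and an action of a finite group $G$ such that
\[
\M_g=[U/G].
\]
By construction all of this lifts to $W(k)$, with a relative normal
crossings boundary.

Let $\widetilde{U}$ be the inverse limit of the pointed connected
finite \'etale covers of $U$. This is the universal cover appearing in
Theorem \ref{main-theorem}. Its homotopy groups are the higher \'etale
homotopy groups of $\M_g$ \cite{AM}. If these are all finite, then
$H^i(\widetilde{U},\Fp)$ is finite for each $i$. In any case
$H^i(\widetilde{U},\Fp)=0$ for $i>2\dim U$.

A finite \'etale cover of the complement of a divisor in a smooth
Deligne--Mumford stack is \emph{tame along} a component $D$ if, on an
\'etale chart, it is tamely ramified at the generic points of $D$. Note
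that ramification is measured on the stack, so the involution of an
elliptic tail does not count as ramification. If a cover $V\to U$ is
tame as a cover of $\M_g$, then it is also tame along
$\overline{U}\smallsetminus U$.

\section{Complete curves in the boundary of $\bM_g$}\label{curves-section}

Let $\X$ be a smooth Deligne--Mumford stack of finite type over $k$.
Let $D$ and $D'$ be smooth divisors that meet transversally, with $D$
irreducible and $D'$ possibly empty. By a \emph{test curve} for
$(\X,D,D')$ we mean a smooth connected projective curve $B$ over an
algebraically closed extension of $k$, together with a morphism
$B\to D$ taking the generic point to the generic point, such that
\begin{itemize}
\item the degree $a$ of $\cO(-D)|_B$ is positive, and
\item the bundle $\Omega^1_{\X}(\log D')|_B$ has a filtration whose
quotients are line bundles of degree at most $a$.
\end{itemize}
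In view of the exact sequence
\[
0\to\cO(-D)|_D\to\Omega^1_{\X}(\log D')|_D\to
\Omega^1_D(\log (D\cap D'))\to 0,
\]
it is enough to check the second condition on the right-hand term.

Let $\Delta_0,\dots,\Delta_{\lfloor g/2\rfloor}$ be the boundary
divisors of $\bM_g$. Recall that the conormal line of the divisor on
which a node persists is the tensor product of the cotangent lines of
the two branches at that node \cite{Knudsen}.

For $i\geq 1$, let $\X_i\subset\bM_g$ be the open substack of curves
that are smooth or have a single node, of type $\Delta_i$. Let $\X_0$
be the open substack of curves that are smooth, or irreducible with one
node, or the union of a smooth curve of genus $g-1$ with a smooth or
nodal elliptic tail. We use the same names for the boundary divisors
and their restrictions to these substacks.

\begin{proposition}\label{test-curves}
If $g\geq 3$, then there are test curves for
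$(\X_i,\Delta_i,\emptyset)$, $i\geq 1$, and for
$(\X_0,\Delta_0,\Delta_1)$.
\end{proposition}

\begin{proof}
Suppose $1\leq i\leq g/2$, and put $h=g-i\geq 2$. The gluing map
$\M_{h,1}\times\M_{i,1}\to\Delta_i$ is \'etale. Let $B$ be the
geometric generic fiber of
\[
\M_{h,1}\times\M_{i,1}\to\M_h\times\M_{i,1}.
\]
It is a curve of genus $h$ along which one branch of the node moves.
Hence $\cO(-\Delta_i)|_B\cong\Omega^1_B$ and $a=2h-2>0$. The bundle
$\Omega^1_{\Delta_i}|_B$ is an extension of $\Omega^1_B$ by a trivial
bundle, so $B$ is a test curve.

For $\Delta_0$, put $h=g-1$ and let $\mathcal{C}\subset\bM_{h,2}$ be
the universal curve over $\M_{h,1}$. Gluing the two marked points gives
an \'etale map $\mathcal{C}\to\Delta_0$, and the preimage of $\Delta_1$
is the tautological section. Let $(B,y)$ be the geometric generic fiber
of $\mathcal{C}\to\M_{h,1}$. On $B$ the cotangent line at the moving
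point is $\Omega^1_B(y)$ and the cotangent line at the other marked
point is $\cO_B(y)$. Therefore $a=2h$. The bundle
$\Omega^1_{\Delta_0}(\log(\Delta_0\cap\Delta_1))|_B$ is an extension of
$\Omega^1_B(y)$, which has degree $2h-1$, by a trivial bundle.
\end{proof}

\section{Test curves and the fundamental group}

The link between test curves and ramification is the following general
statement.

\begin{lemma}\label{criterion}
Suppose that $(\X,D,D')$ admits a test curve. If a finite \'etale cover
$V\to\X\smallsetminus(D\cup D')$ is tame along $D'$, then it is tame
along $D$.
\end{lemma}

This lemma is proved in section \ref{criterion-proof}, using a local
calculation made in section \ref{growth-section}. We first deduce the
results on the fundamental group from it.

\begin{proof}[Proof of Theorem \ref{tame-theorem}]
Apply Lemma \ref{criterion} and Proposition \ref{test-curves} to
$(\X_i,\Delta_i,\emptyset)$. This shows that every cover of $\M_g$ is
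tame along $\Delta_i$ for $i\geq 1$. In particular it is tame along
$\Delta_1$, so the lemma applies to $(\X_0,\Delta_0,\Delta_1)$ as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pi1-corollary}]
Grothendieck's specialization theorem (\cite[XIII]{SGA1},
\cite[Appendix A]{LO}) says that tame covers of $U$ lift uniquely and
functorially to $W(k)$, and that the lift of a connected cover has
connected geometric generic fiber. By Theorem \ref{tame-theorem} it
applies to all covers of $U$. A cover of $\M_g$ is the same as a
$G$-equivariant cover of $U$, so we obtain a surjection
$\widehat{\Gamma}_g\to\pi_1(\M_g)$.

Esnault, Shusterman and Srinivas \cite{ESS} proved that the complement
of a strict normal crossings divisor in a smooth projective variety has
finitely presented tame fundamental group. After blowing up boundary
strata, $U$ has this form. So $\pi_1(\M_g)$ has a finitely presented
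open subgroup and is itself finitely presented.

A connected \'etale cover of the coarse space pulls back to a connected
cover of $\M_g$ on whose fibers all automorphisms of curves act
trivially. Choose a smooth curve of genus $g$ over $W(k)$ that is a
double cover of an elliptic curve if $p\neq 2$, and a cyclic triple
cover of $\mathbb{P}^1$ if $p=2$. Its deck transformation gives a
periodic element of $\Gamma_g$ that acts trivially on the fiber of our
cover. For $g\geq 3$, every nontrivial periodic element other than a
hyperelliptic involution normally generates $\Gamma_g$, by Lanier and
Margalit \cite{LM}. The cover therefore has degree one.
\end{proof}

\begin{remark}
For $g=2$ the divisor $\Delta_1$ has no component of genus at least two
on which to move the node. This is the only place in the proof of
Theorem \ref{tame-theorem} where the hypothesis on $g$ is needed.
\end{remark}

\section{A growth property of wild extensions}\label{growth-section}

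Let $\kappa$ be a field of characteristic $p$, not necessarily perfect,
and let $K=\kappa((t))$. The Hasse derivatives $\partial^{[n]}$ are the
continuous $\kappa$-linear operators with
$\partial^{[n]}t^j=\binom{j}{n}t^{j-n}$. They are the coefficients of
the ring homomorphism
\[
\tau\colon K\to K[[z]],\qquad
\tau(y)=\sum_{n\geq 0}\bigl(t^n\partial^{[n]}y\bigr)z^n,
\]
which substitutes $t(1+z)$ for $t$. By Hensel's lemma, $\tau$ extends
uniquely to a homomorphism $K^{sep}\to K^{sep}[[z]]$ that is the
identity modulo $z$. Call $y\in K^{sep}$ \emph{moderate} if the
valuations of the coefficients of $\tau(y)$ are bounded below.

\begin{lemma}\label{growth-lemma}
If every element of a finite separable extension $L/K$ is moderate,
then $L/K$ is tamely ramified.
\end{lemma}

\begin{proof}
The moderate elements form a subring of $K^{sep}$ containing $K$, and
hence a subfield. It is stable under the Galois group, by the
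uniqueness of $\tau$. We may therefore assume that $L/K$ is Galois, and
we must show that its inertia group has order prime to $p$.

The field $K'=\overline{\kappa}((t))$ is the completion of the
henselian field $K\otimes_\kappa\overline{\kappa}$, which is purely
inseparable over the maximal unramified extension of $K$. So the Galois
group of $LK'/K'$ is the inertia group of $L/K$. All elements of $LK'$
are moderate over $K'$, since those of $L$ and of $K'$ are. Thus we may
also assume that $\kappa$ is algebraically closed.

Suppose that $p$ divides $[L:K]$. The maximal tame subextension is
$K_1=\kappa((s))$, where $s^e=t$ and $p\nmid e$, and the Galois group
of $L/K_1$ is a nontrivial $p$-group. Hence $L$ contains an element $y$
with
\[
y^p-y=f=\sum_{j\geq -m}c_js^j,\qquad c_{-m}\neq 0,\quad m>0,\quad
p\nmid m.
\]
Write $\tau(y)=\sum y_nz^n$ and $\tau(f)=\sum f_nz^n$, and normalize
the valuation by $v(s)=1$. Since
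$\tau(f)=\sum_j c_js^j(1+z)^{j/e}$, we have $v(f_n)\geq -m$ for all $n$
and $v(f_1)=-m$. Comparing coefficients in
$\tau(y)^p-\tau(y)=\tau(f)$ gives
\[
y_1=-f_1,\qquad y_{p^r}=(y_{p^{r-1}})^p-f_{p^r}\quad(r\geq 1).
\]
By induction $v(y_{p^r})=-mp^r$. So $y$ is not moderate, which is a
contradiction.
\end{proof}

\section{Proof of Lemma \ref{criterion}}\label{criterion-proof}

We recall the logarithmic differential operators used in
\cite{Gieseker,Kindler}. All sheaves are on the \'etale site of $\X$.
Let $\cD_n$ be the sheaf of differential operators of order at most $n$
that preserve every power of the ideal of $D'$. Take \'etale
coordinates $s,x_2,\dots,x_d$ with $D'=\{s=0\}$. Then $\cD_n$ is the
free left $\cO$-module on the operators
\[
s^j\partial_s^{[j]}\,\partial_x^{[\alpha]},\qquad j+|\alpha|\leq n.
\]
Away from $D'$ it consists of all operators of order at most $n$. We
have $[\cD_n,\cO]\subset\cD_{n-1}$, and $\cD_n/\cD_{n-1}$ is dual to
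$\Sym^n\Omega^1_{\X}(\log D')$. Differential operators lift uniquely
along \'etale maps, so they act on the functions on $V$.

\begin{proof}[Proof of Lemma \ref{criterion}]
Let $\cE$ be the integral closure of $\cO_{\X}$ in the direct image of
$\cO_V$. It is a coherent reflexive sheaf, so a rational section that
lies in $\cE$ at all points of codimension one lies in $\cE$.

Since $V$ is tame along $D'$, the stalk of $\cE$ at a geometric generic
point of $D'$ is a product of rings $\cO[s^{1/e}]$ with $p\nmid e$.
These are preserved by $\cD_n$, because
$s^j\partial_s^{[j]}s^{i/e}=\binom{i/e}{j}s^{i/e}$. By the Leibniz
rule, $\cD_n\cE$ is a finitely generated module at the generic point of
$D$. Let $b_n\geq 0$ be the least integer such that
\begin{equation}\label{pole-bound}
\cD_n\cE\subset\cE(b_nD)
\end{equation}
holds there. Then \eqref{pole-bound} holds in codimension one, and
hence on all of $\X$. The sequence $b_n$ is nondecreasing and $b_0=0$.

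Let $B$ be a test curve and let $E$ be the quotient of $\cE|_B$ by its
torsion. Fix a filtration of $E$ with line bundle quotients, and let
$c$ be the difference between the largest and the smallest of their
degrees. We claim that
\begin{equation}\label{linear-growth}
b_n\leq n+c/a\qquad\text{for all }n.
\end{equation}
By induction it suffices to treat an $n$ for which $b_n>b_{n-1}$.
Consider the pairing
\[
\cD_n\times\cE\to\cE(b_nD)/\cE((b_n-1)D),\qquad (P,y)\mapsto Py.
\]
It vanishes on $\cD_{n-1}\times\cE$. It is $\cO$-linear in $P$, and it
is $\cO$-linear in $y$ because $[\cD_n,\cO]\subset\cD_{n-1}$. It thus
defines a homomorphism of coherent sheaves
\[
\cE|_D\to\bigl(\Sym^n\Omega^1_{\X}(\log D')\otimes\cE\otimes
\cO(b_nD)\bigr)|_D,
\]
which is nonzero at the generic point by the minimality of $b_n$. The
generic point of $B$ maps to that of $D$, so we obtain a nonzero map of
vector bundles
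\[
E\to\Sym^n\bigl(\Omega^1_{\X}(\log D')|_B\bigr)\otimes E\otimes
\cO(b_nD)|_B.
\]
The symmetric power is filtered by line bundles of degree at most $na$,
and the last factor has degree $-b_na$. Some graded piece of the source
admits a nonzero map to some graded piece of the target. Comparing
their degrees gives $0\leq na+c-b_na$, which is \eqref{linear-growth}.

Now choose \'etale coordinates $t,x_2,\dots,x_d$ on a chart, near a
generic point $\eta$ of $D=\{t=0\}$. The completed local ring at $\eta$
is $\kappa[[t]]$, where $\kappa$ is a finite separable extension of
$k(x_2,\dots,x_d)$. On it the operators $\partial_t^{[n]}$ are the
Hasse derivatives of section \ref{growth-section}. By
\eqref{pole-bound} and \eqref{linear-growth},
\[
t^n\partial_t^{[n]}\cE_\eta\subset t^{-\lfloor c/a\rfloor}\cE_\eta
\qquad\text{for all }n.
\]
The extensions of $\kappa((t))$ determined by $V$ are generated by the
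elements of $\cE_\eta$, so they consist of moderate elements. They are
tame by Lemma \ref{growth-lemma}.
\end{proof}

\section{Tame covers and mod $p$ cohomology}

We turn to Theorem \ref{main-theorem}. Assume $g\geq 3$ and write
$\pi=\pi_1(U)$. A \emph{module} will mean a finite $\Fp$-vector space
with a continuous action of $\pi$, which we also regard as a local
system on $U$.

\begin{proposition}\label{finiteness}
If $H^*(\widetilde{U},\Fp)$ is finite, then so is $H^*(U,\Fp)$.
\end{proposition}

\begin{proof}
We first show, without using the hypothesis, that
$H^i(\pi,M)\to H^i(U,M)$ has finite image for every module $M$. A class
in $H^i(\pi,M)$ comes from $H^i(Q,M)$, where $Q$ is the group of a
finite Galois cover $V\to U$ trivializing $M$. Let $\overline{V}$ be
the normalization of $\overline{U}$ in $V$. By Theorem
\ref{tame-theorem} and Abhyankar's lemma, the stabilizers in $Q$ of the
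geometric points of $\overline{V}$ have order prime to $p$. The
equivariant cohomology group $H^i_Q(\overline{V},M)$ is therefore
$H^i(\overline{U},j_*M)$, where $j$ is the inclusion of $U$. So our map
factors as
\[
H^i(Q,M)\to H^i(\overline{U},j_*M)\to H^i(U,M).
\]
The second arrow does not depend on $Q$, and its source is finite
because $\overline{U}$ is proper and $j_*M$ is constructible.

Now consider the Cartan--Leray spectral sequence
\[
H^i\bigl(\pi,H^j(\widetilde{U},\Fp)\otimes M\bigr)\Longrightarrow
H^{i+j}(U,M).
\]
Under the hypothesis, each $H^j(\widetilde{U},\Fp)\otimes M$ is a
module. The kernel of $H^i(\pi,M)\to H^i(U,M)$ has a finite filtration
by subquotients of cohomology groups of $\pi$ of degree less than $i$,
with coefficients in these modules. The image is finite. By induction
on $i$, the group $H^i(\pi,M)$ is finite for every $M$. All terms of
the spectral sequence are then finite, and the proposition follows.
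\end{proof}

It remains to find infinitely many classes on $U$. We do this in two
ways, in sections \ref{automorphisms} and \ref{genus-three}
respectively.

\begin{lemma}\label{large-genus-lemma}
If $g>p^2/2$, then $H^*(U,\Fp)$ is infinite.
\end{lemma}

\begin{lemma}\label{genus-three-lemma}
If $g=3$ and $p$ is odd, then $H^2(U,\Fp)$ is infinite.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Combine these two lemmas with Proposition \ref{finiteness}. The case
$g=3$, $p=2$ falls under Lemma \ref{large-genus-lemma}.
\end{proof}

\section{Automorphisms of order $p$}\label{automorphisms}

For an element $\sigma\in G$ of order $p$, let $F_\sigma\subset U$ be
its fixed locus, with the reduced structure. The localization argument
of Smith theory applies to \'etale cohomology in the following form.

\begin{lemma}\label{smith}
If $F_\sigma$ carries a regular function that takes infinitely many
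values, then $H^*(U,\Fp)$ is infinite.
\end{lemma}

\begin{proof}
Choose a smooth connected curve $Z\to F_\sigma$ on which the function
is not constant. The image of $\pi_1(Z)\to\pi_1(\mathbb{A}^1)$ has
finite index, so $H^1(\mathbb{A}^1,\Fp)\to H^1(Z,\Fp)$ has finite
kernel. Its source is infinite and it factors through
$H^1(F_\sigma,\Fp)$, so the latter group is infinite too.

Let $P=\langle\sigma\rangle$ and let $u$ be the inclusion of
$U\smallsetminus F_\sigma$ in $U$. The direct image of $u_!\Fp$ on
$U/P$ has stalks that are free over $\Fp[P]$. Hence $H^n_P(U,u_!\Fp)$
is the cohomology of a torsion sheaf on $U/P$, and it vanishes for
$n>2\dim U$. For such $n$,
\[
H^n_P(U,\Fp)\cong H^n_P(F_\sigma,\Fp)\cong
\bigoplus_{j\leq n}H^j(F_\sigma,\Fp),
\]
which is infinite. If $H^*(U,\Fp)$ were finite, then the spectral
sequence $H^i(P,H^j(U,\Fp))\Rightarrow H^{i+j}_P(U,\Fp)$ would show
this group to be finite.
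\end{proof}

To construct such a function we need to know that fixed points of small
multiplicity cannot split in a family. Deformations of this kind were
studied by Pries and Zhu \cite{PZ} and by Dang \cite{Dang}. The
obstruction below, exactness of a differential form, is the one that
appears in \cite{Dang}; we give a direct proof of the case we need.

\begin{lemma}\label{no-splitting}
Let $A$ be a complete discrete valuation ring of characteristic $p$
with algebraically closed residue field $\kappa$. Let $\sigma$ be an
$A$-automorphism of $A[[y]]$ with $\sigma^p=1$. If the reduction of
$\sigma(y)-y$ vanishes to order $e$, where $2\leq e\leq p+1$, then the
$e$ zeros of $\sigma(y)-y$ in the open unit disc coincide.
\end{lemma}

\begin{proof}
By Weierstrass preparation, after a finite extension of $A$ we have
$\sigma(y)-y=u(y)\prod_{i=1}^e(y-a_i)$, with $u$ a unit and all $a_i$
in the maximal ideal. Translate so that $a_1=0$. Suppose that the $a_i$
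are not all zero, let $\rho$ be one of least valuation, and put
$y=\rho w$. Then
\[
\sigma(w)=w+\rho^{e-1}u(\rho w)\prod_i(w-a_i/\rho).
\]
On the ring of restricted power series in $w$ we can therefore write
$\sigma=1+\rho^{e-1}\delta$ with $\delta$ an $A$-linear operator. Since
$e\geq 2$, the reduction of $\delta$ is a derivation of $\kappa[w]$. Up
to a nonzero constant it is $\theta=q(w)\,d/dw$, where $q$ is monic of
degree $e$ and has $r\geq 2$ distinct roots.

We have $(\sigma-1)^p=\sigma^p-1=0$, so $\theta^p=0$ on $\kappa[w]$. As
$\theta^p$ is a derivation, it vanishes on $\kappa(w)$ as well. Choose
$v\in\kappa(w)$ with $\theta v\neq 0$ and $\theta^2v=0$. Then
$\theta(v/\theta v)=1$, so $dw/q$ is exact and has no residues.

The poles of $1/q$ have order at most $e-1\leq p$. We may thus
integrate its partial fraction expansion term by term. This gives a
rational function $f$ of degree $e-r$ with $f'=1/q$ and $f(\infty)=0$.
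Let $n$ be the order of vanishing of $f$ at infinity. Then
$1\leq n\leq e-r<p$, so $f'$ vanishes there to order exactly $n+1$.
Hence $n=e-1$, which contradicts $n\leq e-r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{large-genus-lemma}]
The stabilizer in $G$ of a point of $U$ is the automorphism group of
the corresponding curve. So an element $\sigma$ of order $p$ acts on
the universal curve $Y\to F_\sigma$, with order $p$ on every fiber. Its
fixed scheme $R\subset Y$ is the preimage of the diagonal under
$(1,\sigma)$. It is a relative Cartier divisor, and hence finite and
flat over $F_\sigma$. Let $F_{\sigma,m}$ be the open and closed part of
$F_\sigma$ where it has degree $m$. The Riemann--Hurwitz formula gives
the genus $h$ of the quotient curves there:
\begin{equation}\label{RH}
2g-2=p(2h-2)+(p-1)m.
\end{equation}
By Lemma \ref{smith} it suffices to find, on some $F_{\sigma,m}$, a
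regular function with infinitely many values.

Suppose first that $p=2$. The loci $F_{\sigma,2g+2}$ parametrize the
hyperelliptic curves, so one of them has positive dimension. Let
$\lambda$ be the determinant of the Hodge bundle. A power of $\lambda$
is globally generated on $U$ and defines a map with finite fibers, by
the Torelli theorem and \cite[V.2.3]{FC}. On any family of smooth
hyperelliptic curves, in any characteristic, the discriminant
trivializes $\lambda^{8g+4}$ \cite{dJ}. Sections of a suitable power of
$\lambda$ thus restrict to functions on $F_{\sigma,2g+2}$, and one of
them takes infinitely many values.

Now let $p$ be odd. Choose $m$ with $2\leq m\leq p+1$ and
$m\equiv 2-2g \pmod p$. Then $2g-2-(p-1)m$ is divisible by $2p$, and it
is nonnegative because $2g-2\geq p^2-1$. So \eqref{RH} has an integer
solution $h\geq 1$.

Let $C$ be any smooth curve of genus $h$. Since $H^2(C,\Fp)=0$, the
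localization sequence shows that Artin--Schreier extensions of the
local fields at finitely many points of $C$ can be realized by a
$\Z/p$-cover that is unramified elsewhere. An equation $z^p-z=f$ with a
pole of order $j$ prime to $p$ gives a fixed point of multiplicity
$j+1$. Prescribe one pole of order $m-1$ if $m\leq p$, and two poles of
orders $1$ and $p-2$ if $m=p+1$. The resulting curve has genus $g$. As
$C$ varies we obtain infinitely many curves, so $F_{\sigma,m}$ has
positive dimension for some $\sigma$. We restrict $Y$ and $R$ to this
locus.

For a point of $R$, let $e$ be its multiplicity in the geometric fiber
of $R$ through it. We have $e\leq m\leq p+1$. Also $e\geq 2$, because
an automorphism of order $p$ acts trivially on the tangent line at a
fixed point. Lemma \ref{no-splitting} says that $e$ does not change
under specialization, so it is constant on each connected component $T$
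of $R_{red}$.

Pull $Y$ back to $T$, and let $I$ be the ideal of the tautological
section, with local generator $y$. In the expansion of $\sigma(y)-y$ in
powers of $y$, the coefficients below degree $e$ vanish at every point
of the reduced scheme $T$, so they are zero. The coefficient of $y^e$
is a unit. Hence $\sigma-1$ induces an isomorphism
\[
I/I^2\cong I^e/I^{e+1}.
\]
Writing $\psi$ for the relative cotangent bundle of $Y$, this says that
$\psi^{e-1}$ is trivial on $T$. So $\psi^{p!}$ is trivial on $R_{red}$.

Keel \cite[Theorem 0.4]{Keel} proved that in positive characteristic a
power of $\psi$ is globally generated on $\bM_{g,1}$, and that the
associated morphism contracts no curve meeting $\M_{g,1}$. The map
$R_{red}\to\M_{g,1}$ is quasi-finite and $R$ has positive dimension.
Thus sections of a suitable power of $\psi$ restrict to functions on
$R_{red}$, one of which takes infinitely many values. After raising it
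to a sufficiently large power of $p$, it lifts to a function $\phi$ on
$R$. The coefficients of the characteristic polynomial of $\phi$ for
the finite flat map $R\to F_{\sigma,m}$ are regular functions on
$F_{\sigma,m}$. Every value of $\phi$ is a root of this polynomial at
some point, so one of the coefficients takes infinitely many values.
\end{proof}

\begin{remark}\label{range-remark}
For odd $p$ we used only that \eqref{RH} has a solution with $h\geq 1$
and $2\leq m\leq p+1$. Theorem \ref{main-theorem} therefore holds for
every such $g$. For $p=3$ the solution $h=1$, $m=3$ supplies the one
missing genus, $g=4$.
\end{remark}

\section{Genus three}\label{genus-three}

When $p$ is large there are no automorphisms of order $p$ to use. In
genus three we can find the required classes in local cohomology
instead. Write $\Phi$ for the action of Frobenius on the cohomology of
the structure sheaf, and put $\wp=\Phi-1$.

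\begin{lemma}\label{local-cohomology}
Let $(A,\fm)$ be the local ring of a closed point on a normal surface
over $k$, and let $M=H^2_{\fm}(A)$. Then $M/\wp M$ is infinite.
\end{lemma}

\begin{proof}
Let $M_n\subset M$ be the submodule killed by $\fm^n$. Since $M$ is
Artinian and not finitely generated, the $M_n$ form a strictly
increasing sequence of finite-dimensional vector spaces with union $M$.

The kernel of $\Phi$ is a quotient of $H^1_{\fm}(\Phi_*A/A)$. This
module has finite length, because $\Phi_*A/A$ is locally free on the
punctured spectrum of $A$, which is regular. So $\ker\Phi\subset M_c$
for some $c$. If $\Phi\xi\in M_j$ and $x\in\fm^{\lceil j/p\rceil}$,
then $\Phi(x\xi)=x^p\Phi\xi=0$. Hence
\[
\Phi\xi\in M_j\quad\text{implies}\quad\xi\in M_{\lceil j/p\rceil+c}.
\]

Fix $n$ such that $\lceil j/p\rceil+c<j$ for all $j\geq n$. Suppose
that $\wp\xi\in M_n$ and that $\xi\in M_j$ with $j\geq n$. Then
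$\Phi\xi\in M_j$, so $\xi\in M_{j-1}$. Repeating this, we find that
\[
M_n\cap\wp M\subset\wp(M_{n-1}).
\]
The restriction of $\wp$ to $M_{n-1}$ is a homomorphism of algebraic
groups into some $M_j$. Its image has dimension less than $\dim M_n$,
so it meets $M_n$ in a subgroup of infinite index.
\end{proof}

\begin{proof}[Proof of Lemma \ref{genus-three-lemma}]
Let $H\subset U$ be the hyperelliptic divisor. It is finite over the
moduli space of binary octics with distinct roots, and its complement
is finite over the moduli space of smooth plane quartics. So both are
affine. As $H$ is a Cartier divisor, the local cohomology sequence for
$H$ shows that $H^2(U,\mathcal{F})=0$ for every quasi-coherent sheaf
$\mathcal{F}$.

The Torelli map is finite from $U$ onto an open subset of the Satake
compactification of the moduli space of principally polarized abelian
threefolds. The complement of this subset consists of the products and
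the boundary, and has dimension $4$ \cite{OU,FC}. Normalizing, we
obtain a normal projective compactification $U^*$ of the sixfold $U$
whose boundary has dimension $4$. By Bertini's theorem, the
intersection $\overline{S}$ of four general very ample divisors in
$U^*$ is a normal surface, and it meets the boundary in a finite
nonempty set $\Sigma$. Put $S=\overline{S}\cap U$ and consider the maps
\[
H^1(U,\cO)\to H^1(S,\cO)\to H^2_\Sigma(\overline{S},\cO),
\]
which commute with $\Phi$. The first is surjective, by the vanishing
above applied to the ideal of $S$. The cokernel of the second embeds in
$H^2(\overline{S},\cO)$. It is therefore finite-dimensional, and so
$\wp$ is surjective on it.

It follows that $H^1(U,\cO)/\wp$ surjects onto
$H^2_\Sigma(\overline{S},\cO)/\wp$, which is infinite by Lemma
\ref{local-cohomology}. The Artin--Schreier sequence embeds
$H^1(U,\cO)/\wp$ in $H^2(U,\Fp)$, so this group is infinite too.
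\end{proof}

\end{document}
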